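\documentclass[a4paper,12pt]{article}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[prop]{Remark}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Log}{Log}
\newcommand{\SA}{\mathscr A}
\newcommand{\SB}{\mathscr B}
\newcommand{\CV}{\mathcal V}
\newcommand{\CE}{\mathcal E}
\newcommand{\CF}{\mathcal F}
\newcommand{\CK}{\mathcal K}
\newcommand{\CM}{\mathcal M}
\newcommand{\fB}{\mathfrak B}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}

\title{Completeness of the index for two-dimensional SPT states}
\author{Claude}
\date{Autonomous unpublished manuscript}

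\begin{document}
\maketitle

\begin{abstract}
We prove that 2d short-range entangled states of bosonic lattice systems with a finite on-site symmetry $G$, unitary or anti-unitary, are classified by $H^3(G,U(1))$. In particular, the known index is a complete invariant. For unitary $G$ we also prove that, in every dimension, phases of $G$-invariant invertible states correspond bijectively to stable homotopy classes of families of invertible states over $BG$.
\end{abstract}

\section{Introduction}

A state of a lattice system is short-range entangled (SRE) if an evolution by a local Hamiltonian turns it into a factorized state. When the state has an on-site symmetry $G$, it may be impossible to choose this Hamiltonian symmetric. The resulting classes of states are the symmetry protected (SPT) phases. Chen, Gu, Liu and Wen \cite{CGLW} built such a state in $d$ dimensions from each class in $H^{d+1}(G,U(1))$, and their list is expected to be complete for $d\le2$. For general $d$, Kitaev \cite{Kitaev} proposed that phases of $G$-invariant invertible states are homotopy classes of maps from $BG$ to the space of invertible states (see also \cite{Xiong,GJF}).

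In one dimension the cohomology classification is a theorem \cite{Ogata1,KSY}. In two dimensions Sopenko \cite{Sopenko} and Ogata \cite{Ogata2} constructed an $H^3(G,U(1))$-valued invariant for finite unitary $G$. It has remained open whether states with equal indices lie in the same phase. The closest result is due to Bols, De Roeck, De Wilde and Carvalho \cite{BDDC}, who prove this for states prepared from a symmetric factorized state by a finite-depth circuit that commutes with the symmetry (a symmetric entangler). As for Kitaev's proposal, Kubota \cite{Kubota} constructed a spectrum of invertible phases and a comparison map to families over $BG$, and showed that it is bijective for $d=1$. A related classification up to blend equivalence is given in \cite{CGT}.

In this paper we prove that the index of \cite{Sopenko} is complete, with no further hypothesis (Theorem \ref{thm:2d}). No symmetric entangler is assumed, and the states may have superpolynomially decaying tails. The classification extends to anti-unitary symmetries, and it also holds for finite-depth circuits, which settles the problem as posed in \cite{BDDC}. We then prove Kitaev's proposal for finite unitary $G$ in every dimension, for systems with bounded on-site dimension (Theorem \ref{thm:alld}).

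The proofs make rigorous the picture of fluctuating decorated domain walls \cite{CLV,GJF}. Ancillas with a basis labelled by $G$ play the role of an order parameter, as they do in the disentangling of symmetries of spin chains \cite{BDDC1,SS}. When the domains are large, each configuration of walls can be removed up to a small error, in a way that is local and covariant. Stability of the gap then removes the error exactly. What is left is a Berry phase depending on the ancillas alone, which we analyze by homological algebra.

Section \ref{sec:prelim} contains the setup and the tools. The two-dimensional classification is proved in Section \ref{sec:2d}, and arbitrary dimension is treated in Section \ref{sec:alld}. The stability statement is proved in Appendix \ref{app}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Algebra of observables}

Our lattice is $\ZZ^d$ with the sup metric.\footnote{The Delone sets of \cite{Sopenko} are brought to this form by merging the sites in each unit cube.} We write $B_r(j)$ for a ball, $\bar Z$ for the complement of a set $Z$, and $Z^{+r}$ for its $r$-neighborhood. The sites carry Hilbert spaces $\CV_j$ with $1\le\dim\CV_j\le d_{\max}$, where $d_{\max}$ depends on the system. The quasi-local algebra is $\SA$, and $\SA_Z$ is the subalgebra of observables in $Z$.

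Fix a finite group $G$ and a homomorphism $\varsigma:G\to\{\pm1\}$. Each $\CV_j$ carries operators $R_j(g)$ with $R_j(g)R_j(h)=R_j(gh)$, unitary if $\varsigma(g)=1$ and anti-unitary otherwise. They define linear or anti-linear automorphisms $w^g$ of $\SA$. We write $gA=w^g(A)$, and define $g\psi$ by $(g\psi)(gA)=\psi(A)$ for self-adjoint $A$. The $G$-module $U(1)_\varsigma$ is $U(1)$ with the action $z\mapsto z^{\varsigma(g)}$.

A \emph{regular ancilla} is the space $\CC[G]$ with $R(g)|h\rangle=|gh\rangle$, extended linearly or anti-linearly. It has the invariant unit vector $|+\rangle\propto\sum_h|h\rangle$. The space $\CV_j\otimes\CC[G]$ is a direct sum of regular ancillas, so it also has an invariant unit vector.

A \emph{factorized} state $\psi_0$ is a product of vector states $|0_j\rangle$. We call it \emph{special} if the vectors can be chosen $G$-invariant. Let $\Omega$ be its GNS vector, $P_j=1-|0_j\rangle\langle0_j|$ and $\Pi_Z=\prod_{j\in Z}(1-P_j)$. Let $\CE_Z=\psi_0|_Z\otimes\mathrm{id}$ be the partial expectation over $Z$, so that $\CE_Z(A)\Omega=\Pi_ZA\Omega$. For any state $\rho$ and any set $Z$,
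\begin{equation}\label{gentle}
\sum_{j\in Z}\rho(P_j)\le\eps\quad\Longrightarrow\quad\|\rho-\rho\circ\CE_Z\|\le3\sqrt\eps .
\end{equation}
Indeed, it suffices to test on local $A$ and hence to take $Z$ finite. Then $\rho(1-\Pi_Z)\le\eps$ and $\Pi_ZA\Pi_Z=\CE_Z(A)\Pi_Z$, and the Cauchy--Schwarz inequality applies.

\subsection{Chains and locally generated paths}

The letter $f$ denotes a positive non-increasing function with $f(r)=O(r^{-\infty})$. It may change from line to line. A \emph{chain} is a collection $F=(F_j)$ of observables which is $f$-localized for some $f$: this means that $\|F_j\|\le f(0)$ and $F_j$ is within $f(r)$ of $\SA_{B_r(j)}$ for all $j,r$. A set of chains is \emph{bounded} if one $f$ serves for all of them.

A \emph{Hamiltonian} is a self-adjoint chain $H$. A state $\rho$ is a ground state if $\sum_j\rho(A^*[H_j,A])\ge0$ for all local $A$. A \emph{generator} is a bounded family $F(s)$, $s\in[0,1]$, of anti-self-adjoint chains with each $F_j(s)$ continuous. It defines a \emph{locally generated path} (LGP) by
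\[
\tfrac{d}{ds}\alpha_F(s)(A)=\alpha_F(s)\Big(\sum_j[F_j(s),A]\Big),\qquad\alpha_F(0)=\mathrm{id}.
\]
We write $\alpha_F$ both for the path with its generator and for the endpoint. LGPs form a group: $\alpha_F\circ\alpha_{F'}$ has generator $F'+\alpha_{F'}(s)^{-1}(F)$, and $\alpha_F^{-1}$ has generator $-\alpha_F(s)(F)$. We have $\alpha_{gF}=w^g\alpha_Fw^{g^{-1}}$, and the path is \emph{symmetric} if $gF_j=F_j$ for all $g,j$. A family of generators is \emph{continuous} if it is bounded and continuous in the norm $\sup_{j,s}\|F_j(s)\|$.

An automorphism $\beta$ is \emph{$f$-local} if $\beta^{\pm1}(A)$ is within $|Z|f(r)\|A\|$ of $\SA_{Z^{+r}}$ for all finite $Z$ and $A\in\SA_Z$. Such automorphisms map bounded sets of chains to bounded sets.

We use the following standard consequences of Lieb--Robinson bounds \cite{NSY,TW}. Here $\fB$ is a bounded set and $0<\delta\le1$. The function $f$ and the bounded set $\fB'$ depend on $\fB$, $d$ and the number $\Delta$ below, but \emph{not on the on-site dimensions}.

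\begin{itemize}
\item[(L1)] If $F(s)\in\fB$, the evolution between any two times is $f$-local. If $F(s)\in\delta\fB$ and $H\in\fB$, then $\alpha_F(s)(H)-H\in\delta\fB'$.
\item[(L2)] Let $F(s),F'(s)\in\fB$ and $\delta_j=\int_0^1\|F_j-F_j'\|ds$. By (L1) and Duhamel's formula, for any set $Z$ and $A\in\SA_Z$,
\[
\|\alpha_F(A)-\alpha_{F'}(A)\|\le\|A\|\sum_j\min\{2\delta_j,f(\dist(j,Z))\}.
\]
\item[(L3)] For $\Delta>0$ there is a real odd bounded function $W(t)=O(|t|^{-\infty})$ with the following properties \cite{HW,BMNS}. For Hamiltonians $H,H'\in\fB$ let $\tau^s_t$ be the dynamics of $H(s)=(1-s)H+sH'$, and put
\[
K(H,H')_j(s)=i\int W(t)\,\tau^s_t(H'_j-H_j)\,dt .
\]
If $H'-H\in\delta\fB$, this generator lies in $\delta\fB'$.\footnote{To localize within distance $r$, discard $|t|>r^{1/4}$ and the interactions of range above $\sqrt r$, and use the finite-range Lieb--Robinson bound. Each error is $O(r^{-\infty})$.} On a finite lattice its flow transports the ground state of $H(s)$ over any interval on which this state is unique and has gap at least $\Delta$.
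\end{itemize}
Since $W$ is real and odd, $K(gH,gH')=gK(H,H')$, also for anti-unitary $g$.

\subsection{States and phases}

A state is SRE if it equals $\psi_0\circ\alpha_F$ with $\psi_0$ factorized. Two $G$-invariant states are in the same \emph{$G$-phase}, written $\psi\sim\psi'$, if they are related by a symmetric LGP after stacking with special factorized states and identifying the on-site spaces equivariantly. For trivial $G$ we speak of phases. A state is \emph{stably SRE} if its phase is trivial, and \emph{invertible} if its phase has an inverse under stacking.

Let $\Phi^*$ be the group of invertible phases. Let $\Phi_G^{\rm sre}\subset\Phi_G^{\rm inv}$ be the monoids of $G$-phases of $G$-invariant states which are stably SRE, respectively invertible, when the symmetry is ignored.

If $\zeta$ is $f$-local, the state $\psi_0\circ\zeta$ has the parent Hamiltonian $P^\zeta=(\zeta^{-1}(P_j))$. We call two states \emph{$\eps$-close} if their restrictions to every ball of radius $1/\eps$ differ by at most $\eps$ in norm. The next statement is proved in Appendix \ref{app}.

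\begin{prop}\label{stab}
Given $f,n,d$ there is $\eps>0$, independent of the on-site dimensions, with the following property. Let $\zeta_1,\dots,\zeta_n$ be $f$-local and let the states $\psi_0\circ\zeta_i$ be pairwise $\eps$-close. Then each convex combination $H$ of the $P^{\zeta_i}$ has a unique ground state $\omega_H$. For any two such combinations, $\omega_{H'}=\omega_H\circ\alpha_{K(H,H')}$ with $\Delta=1/(2n)$.
\end{prop}

If all the $\zeta_i$ occurring in $H$ give the same state, that state vanishes on each $H_j\ge0$, so it is $\omega_H$.

\subsection{Controlled paths}

Fix $L\in\mathbb N$ and a compact metric $G$-space $X$ containing $G$ as an orbit. In Section \ref{sec:2d} we only need $X=G$. A \emph{configuration} is a collection $x=(x_a)_{a\in\ZZ^d}$ of points of $X$, with $x_a$ located at the site $La$.

A \emph{controlled chain} is a bounded family of chains $F(x)$ with two properties. First, $\|F_j(x)-F_j(x')\|\le f(r)$ if $x$ and $x'$ agree within distance $r$ of $j$. Second, $F$ is uniformly continuous for the sup metric on configurations and the sup norm on chains. It is \emph{covariant} if $F(gx)=gF(x)$. By the estimates in (L1)--(L3), the group operations on LGPs, their action on chains, and the operation $K$ preserve controlled chains and continuity in parameters. They also preserve covariance.

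Let $\SB$ be the system with a regular ancilla at each site $La$, and let $\chi_1$ be the product of the states $|+\rangle$. Restricted to configurations in $G$, a controlled LGP $\eta_x=\alpha_{F(x)}$ defines an LGP $\eta$ of $\SA\otimes\SB$ whose generator is diagonal in the ancillas. If $F$ is covariant, $\eta$ is symmetric.

\begin{lemma}\label{straight}
Let $\psi_0$ be special, let $\psi=\psi_0\circ\zeta$ and $\psi'=\psi_0\circ\zeta'$ be $G$-invariant, and let $\gamma$ be a covariant controlled LGP. Suppose that $\zeta,\zeta'$ and all $\gamma_x$ are $f$-local. There is $\eps>0$, depending only on $f,|G|,d$, such that if every $\psi\circ\gamma_x$ is $\eps$-close to $\psi'$, then some covariant controlled LGP $\eta$ satisfies $\psi\circ\eta_x=\psi'$ for all $x$.
\end{lemma}

\begin{proof}
The automorphisms $w^g\zeta w^{g^{-1}}$ all take $\psi_0$ to $\psi$. The average $H$ of their parent Hamiltonians is $G$-invariant term by term. Define $H'$ in the same way from $\zeta'$. Proposition \ref{stab} applies to the $2|G|$ automorphisms $w^g\zeta w^{g^{-1}}\gamma_x$ and $w^g\zeta'w^{g^{-1}}$. So we can take $\eta_x=\gamma_x\circ\alpha_{K(\gamma_x^{-1}(H),H')}$.
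\end{proof}

Let $\eta$ be a controlled LGP, and let $x,x'$ differ at finitely many points. Define a unitary $u(x,x')\in\SA$ as the value at $s=1$ of the solution of
\[
\dot u=\eta_x(s)\Big(\sum_j\big(F_j(x)-F_j(x')\big)\Big)u,\qquad u(0)=1 .
\]
The sum converges absolutely. If only finitely many $F_j$ are non-zero, then $\eta_x=\Ad U_x$ with $\dot U_x=U_x\sum_jF_j(x)$, and $u(x,x')=U_xU_{x'}^*$. The following identities are evident in that case and pass to the limit by (L2):
\begin{gather}
\eta_x=\Ad u(x,x')\circ\eta_{x'},\qquad u(x,x')u(x',x'')=u(x,x''),\label{u1}\\
u^{\xi\circ\eta}(x,x')=\xi_x\big(u^\eta(x,x')\big)\,u^\xi(x,x'),\label{u2}\\
\big((\psi\otimes\chi_1)\circ\eta\big)\big(A\otimes|y\rangle\langle y'|\big)=|G|^{-|S|}\int\psi\big(\eta_x(A)\,u(x,x')\big).\label{u3}
\end{gather}
In \eqref{u3}, $S$ is a finite set of ancillas and $y,y'\in G^S$. The configurations $x,x'$ extend $y,y'$ by the same uniformly random elements of $G$, over which we integrate.

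A \emph{Berry cocycle} is a $U(1)$-valued function $c$ on pairs of configurations differing at finitely many points, which satisfies $c(x,x')c(x',x'')=c(x,x'')$ and is regular in the following sense. On pairs differing only at $a$ it is uniformly continuous, uniformly in $a$, and it changes by at most $f(r)$ when the common entries are changed at distance more than $r$ from $La$. It is \emph{invariant} if $c(gx,gx')=c(x,x')^{\varsigma(g)}$. We put
\[
\chi_c(|y\rangle\langle y'|)=|G|^{-|S|}\int c(x,x').
\]
A \emph{potential} is a controlled chain $\theta$ with values in $i\RR$. Writing $\nabla\theta(x,x')=\sum_j(\theta_j(x)-\theta_j(x'))$, we have $\chi_c\circ\alpha_\theta=\chi_{c\,e^{\nabla\theta}}$.

\begin{lemma}\label{berry}
\begin{itemize}
\item[(a)] Suppose $\psi$ is pure and $\psi\circ\eta_x=\psi'$ for all $x$. Then $c=\psi(u)$ is a Berry cocycle and $(\psi\otimes\chi_1)\circ\eta=\psi'\otimes\chi_c$. If $\psi$ is $G$-invariant and $\eta$ is covariant, $c$ is invariant.
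\item[(b)] If $X=G$, every Berry cocycle equals $e^{\nabla\theta}$ for a potential $\theta$. If $c$ has finite range, $\theta$ can be chosen of finite range.
\item[(c)] If $X$ is a connected and simply connected polyhedron, $c$ has a unique additive logarithm $\log c$ which is continuous in any finite set of entries. Moreover $\log c=\nabla\theta$ for a potential $\theta$ depending linearly on $\log c$ and continuously on $c$. If $c$ is invariant, there is a covariant such $\theta$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) By \eqref{u1}, $\Ad u$ preserves $\psi$. By purity, $u$ multiplies the GNS vector by a phase, so $\psi(Au)=\psi(A)\psi(u)$. Now use \eqref{u1} and \eqref{u3}. Regularity and invariance follow from the equation for $u$ and (L2).

(b) We telescope, as one does for Gibbs specifications. Enumerate $\ZZ^d$ as $a_1,a_2,\dots$. Let $x_{\le m}$ agree with $x$ at $a_1,\dots,a_m$ and equal $1\in G$ elsewhere. Put $c_m(x)=c(x_{\le m},x_{\le m-1})$. Then
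\[
\prod_{m\le n}c_m(x)/c_m(x')=c(x_{\le n},x'_{\le n})\longrightarrow c(x,x').
\]
Choose $r$ with $f(r)<1$, and let $c_m^0$ be $c_m$ with all entries farther than $r$ from $La_m$ set to $1$. Using the principal logarithm, take $\theta_{La_m}=\Log c_m^0+\Log(c_m/c_m^0)$.

(c) Fix the entries outside a finite set $S$. Then $c$ is a map $X^S\times X^S\to U(1)$, and it has a unique continuous logarithm vanishing on the diagonal. Uniqueness gives additivity and compatibility for different $S$. It also shows that $\log c$ is invariant if $c$ is.

If two such maps are uniformly close, their logarithms differ by the principal logarithm of their ratio. This gives the decay of $\log c$ in distant entries and its continuous dependence on $c$. Also $\log c=\Log c$ when one entry is moved a small distance. Any move of one entry is a bounded number of small moves, so on such pairs $\log c$ is bounded and uniformly continuous. Hence $\theta_{La_m}(x)=\log c(x_{\le m},x_{\le m-1})$ is a potential, and $\nabla\theta=\log c$ as in (b). If $c$ is invariant, average $\theta$ over $G$.
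\end{proof}

\subsection{Defect states}

Let $d=2$, $\Lambda_-=\{j_1<0\}$ and $\Lambda_+=\{j_1\ge0\}$. A \emph{line defect} is an SRE state $\sigma=\psi_1\circ\alpha_F$, with $\psi_1$ factorized, such that $\sigma(P_j)\le f(|j_2|)$ for the projections $P_j$ of some factorized state $\psi_0$. The next lemma is a variant of the splitting and truncation arguments of \cite{Matsui,KSY,Sopenko}.

\begin{lemma}\label{cut}
Let $\sigma$ be a line defect.
\begin{itemize}
\item[(a)] Its GNS space is $\CK_-\otimes\CK_+$, with $\SA_{\Lambda_\pm}$ acting irreducibly on $\CK_\pm$.
\item[(b)] Suppose all $\dim\CV_j\ge2$, and let $M=[-m,m)^2$. There is a unitary $U\in\SA_M$ such that $\sigma\circ\Ad U$ is within $O(m^{-\infty})$ in norm of a product of states on $\Lambda_-$ and $\Lambda_+$. The bound depends only on $f$, $d_{\max}$ and the localization of $F$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $\approx$ for equality up to $O(m^{-\infty})$. Split $\bar M$ into $Z=\{j\notin M:|j_2|\ge|j_1|\}$ and the rest $Y$. By \eqref{gentle}, $\sigma|_{\bar M}\approx\sigma|_Y\otimes\psi_0|_Z$.

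Let $F'_j$ be the normalized partial trace of $F_j$ over the half-plane $\Lambda_\pm$ not containing $j$. Then $\|F_j-F_j'\|\le f(|j_1|)$. Every $k\in Y$ has $|k_1|=|k|\ge m$, so
\[
2\dist(j,Y)+|j_1|\ge\max(m,|j|).
\]
By (L2), $\sigma|_Y\approx(\psi_1\circ\alpha_{F'})|_Y$, which is a product over the two half-planes. Therefore
\begin{equation}\label{cluster}
\sigma|_{\bar M}\approx\sigma_-\otimes\sigma_+,\qquad\sigma_\pm=\sigma|_{\Lambda_\pm\setminus M}.
\end{equation}

Since $\sigma$ is pure, both sides of \eqref{cluster} are factor states, and the left one is of type I because $M$ is finite. For large $m$ their distance is less than $2$. So they are not disjoint, and hence they are quasi-equivalent \cite{BR}. Thus $\sigma_\pm$ are of type I, and the GNS space is $\CK'_-\otimes\CV_M\otimes\CK'_+$ with $\SA_{\Lambda_\pm\setminus M}$ irreducible on $\CK'_\pm$. This proves (a).

The state $\sigma|_M$ has weight $\approx1$ on the subspace where all sites with $|j_2|>\sqrt m$ are in the state $|0_j\rangle$. For large $m$ its dimension $n$ satisfies
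\[
n\le d_{\max}^{\,2m(2\sqrt m+1)}\le2^{2m^2}\le\dim\CV_{M\cap\Lambda_\pm}.
\]
By the Schmidt decomposition, the $n$ largest eigenvalues of $\sigma|_{\bar M}$ have sum $\approx1$. By \eqref{cluster} the same holds for $\sigma_-\otimes\sigma_+$, and so for each $\sigma_\pm$. Hence there are unit vectors $\xi_\pm\in\CK'_\pm\otimes\CV_{M\cap\Lambda_\pm}$ whose restrictions to $\CK'_\pm$ are $\approx\sigma_\pm$. By \eqref{cluster} and Uhlmann's theorem, a unitary on $\CV_M$ maps the GNS vector to a vector $\approx\xi_-\otimes\xi_+$.
\end{proof}

\section{The classification of 2d SPT states}\label{sec:2d}

In this section $d=2$.

\subsection{Cocycle states}

We recast the construction of \cite{CGLW}. Tile the plane by square bricks of even side $R$, in horizontal rows, with consecutive rows shifted by $R/2$. The nerve of the tiling is a triangular lattice, whose triangles we orient counterclockwise. A set of diameter less than $R/2$ meets only bricks that form a simplex.

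Take any system of regular ancillas with at least one in each brick. For a simplex $\tau$, let $\CF_\tau$ be the group of $U(1)$-valued functions of the configuration in the bricks of $\tau$, with the action $(g\varphi)(x)=\varphi(g^{-1}x)^{\varsigma(g)}$. Put $C^k=\prod_{\dim\tau=k}\CF_\tau$, and let $\p$ be the simplicial coboundary. To $\varphi\in C^2$ we associate
\[
\pi(\varphi)(x,x')=\prod_T\varphi_T(x)/\varphi_T(x'),\qquad\chi_{\pi(\varphi)}=\chi_1\circ\prod_T\Ad\varphi_T ,
\]
where $T$ runs over the triangles. Let $\CM=\pi(C^2)$. For $c\in\CM^G$ the \emph{cocycle state} $\chi_c$ is $G$-invariant and SRE.

\begin{lemma}\label{resol}
The sequence $1\to U(1)_\varsigma\to C^0\to C^1\to C^2\to\CM\to1$ is exact, and it induces an isomorphism $\CM^G/\pi\big((C^2)^G\big)\cong H^3(G,U(1)_\varsigma)$.
\end{lemma}

\begin{proof}
Choose a base configuration in each brick. Let $\CF'_\tau\subset\CF_\tau$ consist of the functions that equal $1$ whenever some brick of $\tau$ is in its base configuration, and put $\CF'_\emptyset=U(1)$. By inclusion--exclusion, $\CF_{\tau'}=\prod_{\tau\subseteq\tau'}\CF'_\tau$. So $C^\bullet$ is the product over $\tau$ of the complexes of $\CF'_\tau$-valued cochains supported on simplices containing $\tau$.

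For $\tau=\emptyset$ this is the cochain complex of the plane, with cohomology $U(1)$ in degree $0$. For $\tau\neq\emptyset$ it computes the compactly supported cohomology of the open star of $\tau$, an open disk. This is $\CF'_\tau$ in degree $2$, the class being the product over the triangles containing $\tau$. Finally, $\pi(\varphi)=1$ exactly when all these products are $1$. To see this, compare the base configuration with those that differ from it only on $\tau$, and use induction on $\dim\tau$. This proves exactness.

Each $C^k$ consists of all $U(1)$-valued functions on a free $G$-set. It is therefore coinduced, and $H^i(G,C^k)=0$ for $i>0$. Dimension shifting gives the isomorphism.
\end{proof}

Explicitly, let $\delta$ be the group coboundary. The class of $c=\pi(\varphi)\in\CM^G$ is $[\nu]$, where
\begin{equation}\label{descent}
\delta\varphi=\p p,\qquad\delta p=\p q,\qquad\delta q=\nu,
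\end{equation}
with $p(g)\in C^1$, $q(g,h)\in C^0$ and $\nu(g,h,k)\in U(1)$.

An invariant $\varphi_T$ has an invariant logarithm bounded by $\pi$, chosen on orbit representatives. So $\prod_T\Ad\varphi_T$ is a symmetric LGP for $\varphi\in(C^2)^G$, and the $G$-phase of $\chi_c$ depends only on $[\nu]$. Adding ancillas on which $c$ does not depend changes neither this phase nor \eqref{descent}. On disjoint sets of ancillas, $\chi_{c}\otimes\chi_{c'}=\chi_{cc'}$. We thus get a homomorphism, independent of the choice of ancillas,
\[
\Theta_R:H^3(G,U(1)_\varsigma)\to\Phi_G^{\rm sre}.
\]

The next proof is the edge anomaly argument of \cite{EN}, in the operator-algebraic form of \cite{KS}.

\begin{prop}\label{inj}
$\Theta_R$ is injective.
\end{prop}

\begin{proof}
Suppose $\chi_c\otimes\psi_0=\psi_1\circ\alpha_F$ with $\psi_0,\psi_1$ special and $F$ symmetric. Let $F^\downarrow$ consist of the terms with $j_2<0$. Take a row of bricks meeting the horizontal axis, and let $C$ be the product of $\Ad\varphi_T$ over the triangles below the corresponding line of the nerve. By (L2), the state
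\[
\sigma=\psi_1\circ\alpha_{F^\downarrow}\circ C^{-1}
\]
is a line defect: it approaches $\psi_1$ far above the axis and $\chi_1\otimes\psi_0$ far below. It is invariant under
\[
\gamma^g=C\circ w^g\circ C^{-1}=\prod_e\Ad p_e(g)\circ w^g .
\]
Here $e$ runs over the edges of the line, oriented to the right, and we used \eqref{descent}. So $\gamma^g$ is implemented by a unitary or anti-unitary operator on the GNS space $\CK_-\otimes\CK_+$ of Lemma \ref{cut}(a).

Define $\gamma^g_\pm$ on $\SA_{\Lambda_\pm}$ by keeping only the edges whose two bricks lie in $\Lambda_\pm$. Then $\gamma^g$ and $\gamma^g_-\otimes\gamma^g_+$ differ by an inner automorphism. Hence $\gamma_+^g$ extends to $B(\CK_+)$ and is implemented there by a unitary or anti-unitary $V_g$.

Let $v$ be the first brick of the row in $\Lambda_+$. By $\delta p=\p q$ the product over the edges telescopes, giving $\gamma_+^g\gamma_+^h=\Ad q_v(g,h)^{-1}\circ\gamma_+^{gh}$. By irreducibility,
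\[
V_gV_h=\mu(g,h)\,q_v(g,h)^{-1}V_{gh}
\]
with $\mu(g,h)\in U(1)$. On diagonal observables $\gamma_+^g$ acts as $w^g$. Associativity therefore gives $\nu=\delta q_v=\delta\mu$.
\end{proof}

\subsection{Removing the domain walls}

\begin{prop}\label{walls}
Every $G$-invariant stably SRE state $\psi$ is in the $G$-phase of $\chi_c$, for some $L$ and some invariant Berry cocycle $c$ with $X=G$.
\end{prop}

\begin{proof}
After stacking we may assume that all $\dim\CV_j\ge2$ and that $\psi\circ\alpha_F=\psi_0$ with $\psi_0$ special. Then $\psi\circ\alpha_{gF}=\psi_0$ for every $g$.

Let $L=8m$ with $m$ a large multiple of $4$. We write $\approx$ for equality up to $O(m^{-\infty})$, uniformly in positions and configurations. We use two tilings, by \emph{blocks} $La+[0,L)^2$ and by \emph{cells} $D_v=Lv+[-L/2,L/2)^2$. Each edge $e$ between two blocks is bisected by a boundary between two cells. Let $M_e$ be the translate of $[-m,m)^2$ to its midpoint. These squares are at distance at least $2m$ from each other.

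For $j$ in the block $a$ put $F_j(x)=x_aF_j$. This is a covariant controlled generator, localized uniformly in $m$. Let $\omega_x=\psi\circ\alpha_{F(x)}$. Then $\omega_{gx}=g\omega_x$, and $\omega_x=\psi_0$ for constant $x$. By (L2), if $Z$ is finite and $x=x'$ on all blocks meeting $Z^{+r}$, then
\begin{equation}\label{loc}
\|(\omega_x-\omega_{x'})|_Z\|\le|Z|f(r).
\end{equation}

\emph{Step 1: cutting the walls.} Let $e$ separate the blocks $a$ and $a'$. Let $\sigma_e$ be the state $\omega$ for the configuration that equals $x_a$ on one side of the line through $e$ and $x_{a'}$ on the other. By \eqref{loc} it is a line defect along that line, with uniform bounds. Lemma \ref{cut}(b) gives a unitary $U_e(x_a,x_{a'})\in\SA_{M_e}$ such that $\sigma_e\circ\Ad U_e$ is $\approx$ a product across the bisector of $e$. We choose it for $x_a=1$ and extend covariantly. Put
\[
\upsilon_x=\prod_e\Ad U_e,\qquad\omega'_x=\omega_x\circ\upsilon_x .
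\]

\emph{Step 2: the cells are almost pure.} Fix $x$ and a cell $D$, and let $\rho=\omega'_x|_D\otimes\omega'_x|_{\bar D}$. Let $b$ be a ball of radius $m/4$. It meets at most one $M_e$. Let $b'=b\cup M_e$ if it meets one, and $b'=b$ otherwise. We claim that $\rho|_{b'}\approx\omega'_x|_{b'}$. There are three cases.
\begin{itemize}
\item If $b$ meets $M_e$, then $b'$ lies in the two cells separated by the bisector of $e$, at distance at least $2m$ from all blocks other than $a,a'$. By \eqref{loc}, $\omega'_x\approx\sigma_e\circ\Ad U_e$ on $b'$, and this is $\approx$ a product across the bisector.
\item If $b$ meets no $M_e$ and lies in one cell, the restrictions are equal.
\item If $b$ meets no $M_e$ and meets two cells, it is at distance at least $m$ from all blocks but one. By \eqref{loc}, $\omega'_x\approx\psi_0$ on $b$.
\end{itemize}

Write $\omega'_x=\psi_0\circ\zeta$ with $\zeta=\alpha_F^{-1}\circ\alpha_{F(x)}\circ\upsilon_x$, so that $\omega_x'(P_j^\zeta)=0$. By (L1), $P^\zeta_j$ is $\approx$ an observable in $b'$, where $b$ is centered at $j$. So the claim gives $\rho(P_j^\zeta)\approx0$. If $r=\dist(j,D)\ge L$, then $P_j^\zeta$ is within $f(r/2)$ of $\SA_{\bar D}$, and $\rho(P_j^\zeta)\le2f(r/2)$. Hence $\sum_j\rho(P^\zeta_j)\approx0$.

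By \eqref{gentle} applied to $\rho\circ\zeta^{-1}$ on the whole lattice, $\rho\approx\omega'_x$ in norm. Let $\lambda_i$ be the eigenvalues of $\omega'_x|_D$. In the GNS space of the pure state $\omega'_x$, the density matrix of $\rho$ has expectation $\sum_i\lambda_i^3$ in the GNS vector. So this sum is $\approx1$, and $\omega'_x|_D$ is $\approx$ a pure state.

\emph{Step 3: rotating the cells.} By \eqref{loc}, $\omega'_x|_{D_v}$ depends, up to $\approx$, only on the values of $x$ on the four blocks meeting $D_v$. For one quadruple in each $G$-orbit, choose a unitary $U_v\in\SA_{D_v}$ with $\omega'_x\circ\Ad U_v\approx\psi_0$ on $D_v$, and extend covariantly. Put
\[
\gamma_x=\alpha_{F(x)}\circ\upsilon_x\circ\prod_v\Ad U_v .
\]
Taking logarithms of the gates on orbit representatives shows that $\gamma$ is a covariant controlled LGP. For all $x$ and $v$ we have $\psi\circ\gamma_x\approx\psi_0$ on $D_v$.

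\emph{Step 4: removing the error.} Regard each cell as one site. On this coarse lattice $\alpha_F$ and $\gamma_x$ are $f$-local with $f$ \emph{independent of $m$}. Indeed, the two layers of gates have range at most one, and the bound in (L1) becomes $L^2f(Lr)\le\sup_{s\ge r}s^2f(s)$ for $r\ge1$. Let $\eps$ be given by Lemma \ref{straight}. It does not depend on the dimension of the cells, and so not on $m$.

By \eqref{gentle}, for large $m$ all $\psi\circ\gamma_x$ are $\eps$-close to $\psi_0$ on the coarse lattice. We obtain a covariant controlled LGP $\eta$ with $\psi\circ\eta_x=\psi_0$. As $m$ is now fixed, it is also one on the original lattice. By Lemma \ref{berry}(a), $(\psi\otimes\chi_1)\circ\eta=\psi_0\otimes\chi_c$ with $c$ invariant.
\end{proof}

\subsection{Completeness}

\begin{theorem}\label{thm:2d}
Let $d=2$, and let the finite group $G$ act on-site by unitary and anti-unitary operators.
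\begin{itemize}
\item[(i)] Every $G$-invariant stably SRE state is in the $G$-phase of a cocycle state, and $\Phi_G^{\rm sre}\cong H^3(G,U(1)_\varsigma)$.
\item[(ii)] Let the action be unitary. Two $G$-invariant invertible states are in the same $G$-phase if and only if they are in the same phase and have the same index in the sense of \cite{Sopenko}. This gives $\Phi_G^{\rm inv}\cong\Phi^*\times H^3(G,U(1))$.
\item[(iii)] Statement (i) also holds if SRE states are defined by finite-depth circuits and $G$-phases by finite-depth circuits with symmetric gates.
\end{itemize}
\end{theorem}

\begin{proof}
(i) By Proposition \ref{walls}, any $G$-phase in $\Phi_G^{\rm sre}$ contains a state $\chi_c$ with $c$ invariant. Write $c=e^{\nabla\theta}$ by Lemma \ref{berry}(b), and let $\bar\theta$ be the average of the translates of $\theta$ under $G$. It is covariant, so $\chi_c\sim\chi_{c'}$ for the invariant cocycle $c'=c\,e^{-\nabla\bar\theta}$.

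Every translate of $\theta$ is a potential for $c$, so $(c')^{|G|}=1$. A Berry cocycle with finitely many values has finite range, because its changes of size at most $f(r)$ must vanish for large $r$. By Lemma \ref{berry}(b), $c'$ has a potential of finite range. Hence $c'\in\CM^G$ for all large $R$.

Thus any finite subset of $\Phi_G^{\rm sre}$ lies in the image of a single $\Theta_R$. The group $H^3(G,U(1)_\varsigma)$ is finite, so $|\Phi_G^{\rm sre}|\le|H^3(G,U(1)_\varsigma)|$. By Proposition \ref{inj}, every $\Theta_R$ is an isomorphism.

(ii) By \cite[Section 3]{Sopenko}, the index is an invariant of the $G$-phase, is multiplicative under stacking, and takes every value in $H^3(G,U(1))$ on SRE states. By (i) it restricts to a surjection between finite groups of equal order, so it is bijective on $\Phi_G^{\rm sre}$.

For invertible $\psi$, let $\psi^\circ$ and $\bar\psi$ be a copy and an inverse of $\psi$, both with trivial action. The index of $\psi$ is by definition that of $\psi\otimes\bar\psi$. Since $\psi\sim\psi^\circ\otimes(\psi\otimes\bar\psi)$, the claim follows.

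(iii) Invariant functions $\varphi_T$ are symmetric gates, so $\Theta_R$ is still well defined. In Proposition \ref{inj} we keep the gates below the axis in place of $F^\downarrow$. In Proposition \ref{walls} we replace each gate $U$ of the disentangling circuit by $x_aU$, where $a$ is the block containing a chosen site of its support. For large $m$ the line defects equal $\psi_0$ outside a fixed strip, and both \eqref{cluster} and \eqref{loc} hold with zero error. So every $\approx$ in Lemma \ref{cut} and Steps 1--3 is an equality, and $\psi\circ\gamma_x=\psi_0$.

Now $\gamma$ is a circuit with symmetric gates on $\SA\otimes\SB$. The unitary $u(x,x')=U_xU_{x'}^*$, with $U_x$ the formal product of the gates, is local and depends only on nearby entries. So $c$ has finite range, and the counting argument in (i) applies.
\end{proof}

\begin{remark}
Cocycle states have symmetric entanglers. By (iii), every $G$-invariant state prepared by a finite-depth circuit therefore has one after stacking with a special factorized state. So the hypothesis of \cite{BDDC} always holds stably.
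\end{remark}

\section{Arbitrary dimension}\label{sec:alld}

In this section $d\ge1$ is arbitrary and the action of $G$ is unitary.

\subsection{Families of states}

Let $Y$ be a compact polyhedron with a simplicial $G$-action. A \emph{family} over $Y$ consists of invertible states $\psi_y$ on one system, such that near each point $\psi_y=\psi_*\circ\alpha_{F(y)}$ for a fixed state $\psi_*$ and a continuous $F$. It is \emph{equivariant} if $\psi_{gy}=g\psi_y$; no condition is put on $F$. A homotopy is a family over $Y\times[0,1]$.

Let $\CK_G(Y)$ be the monoid of equivariant families modulo equivariant homotopy, stacking with special factorized states, and equivariant on-site identifications. For the trivial group we write $\CK(Y)$. This is the set of stable homotopy classes of maps from $Y$ to the space of invertible states. A symmetric LGP gives the homotopy $\psi\circ\alpha_{tF}$, so constant families define a homomorphism $\Phi_G^{\rm inv}\to\CK_G(Y)$.

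\begin{lemma}\label{lift}
Let $G$ act freely on $Y$, and let $\psi_{y,t}$ be an equivariant homotopy. Then $\psi_{y,1}=\psi_{y,0}\circ\alpha_{F(y)}$ for a continuous $F$ with $F(gy)=gF(y)$.
\end{lemma}

\begin{proof}
After subdividing $[0,1]$, we can cover $Y$ by the translates of finitely many open sets $O_i$, each with disjoint translates, such that $\psi_{y,t}=\psi_i\circ\beta^i_{y,t}$ on $O_i\times[0,1]$ for continuous LGPs $\beta^i$. Let $\rho_i$ be an invariant partition of unity subordinate to the sets $GO_i$, and let $t_i=\rho_1+\dots+\rho_i$.

For $y\in O_i$, the LGP $(\beta^i_{y,t_{i-1}(y)})^{-1}\circ\beta^i_{y,t_i(y)}$ takes $\psi_{y,t_{i-1}(y)}$ to $\psi_{y,t_i(y)}$. Its generator vanishes where $\rho_i=0$. Extend it equivariantly to $GO_i$ and by zero elsewhere, and compose over $i$.
\end{proof}

\begin{lemma}\label{borel}
If $G$ acts freely on $Y$, then pull-back, with the trivial on-site action, is a bijection $\CK(Y/G)\to\CK_G(Y)$.
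\end{lemma}

\begin{proof}
Let $\iota_j(y):\CV_j\to\CV'_j$ be equivariant families of isometries, equicontinuous in $y$. Pushing a family of states forward along $\bigotimes_j\iota_j(y)$ gives a family. Indeed, $\iota_j(y)$ differs locally from a constant $\iota_j$ by a unitary close to $1$. For constant $\iota_j$, generators are pushed forward by the product of the unital completely positive maps $A\mapsto\iota_jA\iota_j^*+\mathrm{tr}(A)(1-\iota_j\iota_j^*)$, where the trace is normalized.

Suppose $\CV_j$ and $\CV'_j$ have invariant unit vectors $v$ and $v'$. Then the push-forward does not change the class. To see this, note that the isometries
\[
\xi\mapsto\xi\otimes v'\otimes|0\rangle,\qquad\xi\mapsto v\otimes\iota_j(y)\xi\otimes|1\rangle
\]
into $\CV_j\otimes\CV'_j\otimes\CC^2$ have orthogonal ranges, so one can be rotated into the other.

After stacking with regular ancillas, the $\CV_j$ have invariant vectors and fall into finitely many isomorphism types. Embedding the bundles $Y\times_G\CV_j$ into trivial bundles gives isometries $\iota_j(y)$ into spaces with trivial action. The push-forward of an equivariant family then descends to $Y/G$, which proves surjectivity.

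If two families over $Y/G$ become equivalent over $Y$, push the equivariant homotopy forward in the same way. It descends to a homotopy over $Y/G$. Its ends are push-forwards of the given families along isometries defined over $Y/G$, so they have the given classes.
\end{proof}

Let $E_m$ be the join of $m+1$ copies of $G$. It is a free $G$-space of dimension $m$, it is $(m-1)$-connected, and the spaces $E_m/G$ are skeleta of $BG$. Put
\[
\CK(BG)=\varprojlim_m\CK(E_m/G)=\varprojlim_m\CK_G(E_m).
\]
Constant families define a homomorphism $\Ind:\Phi_G^{\rm inv}\to\CK(BG)$. This is Kitaev's construction, and the analogue of the comparison map of \cite{Kubota}.

\subsection{The classification}

\begin{theorem}\label{thm:alld}
For every $d\ge1$ and every finite group $G$ acting unitarily, the map $\Ind:\Phi_G^{\rm inv}\to\CK(BG)$ is an isomorphism. Its component in $\CK(E_n/G)$, $n=3\cdot2^d-1$, is already injective.
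\end{theorem}

\begin{proof}
Take $X=E_2$, which is simply connected, and view $E_n$ as the join of $2^d$ copies of $X$ labelled by $(\ZZ/2)^d$. A configuration $x$ defines a texture
\[
e_x(j)=\sum_a\lambda(j/L-a)\,x_a\in E_n,\qquad\lambda(s)=\prod_{i=1}^d\max(0,1-|s_i|),
\]
where $x_a$ is placed in the copy labelled by $a\bmod2$. At most one $a$ with a given label contributes, so this is well defined. The point $e_x(j)$ is equivariant in $x$ and depends only on entries within distance $L$ of $j$. It changes by $O(1/L)$ between neighboring sites.

Let $F(e)$ be a continuous family of generators over a compact space, and let $e(j)$ be any texture that changes by $O(1/L)$ between neighbors. The generator $F^e_j=F_j(e(j))$ is localized uniformly in $L$. By (L2) and dominated convergence, for each $r$,
\begin{equation}\label{slow}
\big\|(\alpha_{F^e}-\alpha_{F(e(k))})|_{\SA_{B_r(k)}}\big\|\longrightarrow0\qquad(L\to\infty),
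\end{equation}
uniformly in $k$ and in the texture.

\emph{Injectivity.} Let $\psi,\psi'$ have the same class in $\CK_G(E_n)$. By Lemma \ref{lift}, after stacking there is a continuous equivariant $F$ with $\psi\circ\alpha_{F(e)}=\psi'$ for all $e\in E_n$. Stacking with an inverse of $\psi$ with trivial action is reversible on $G$-phases. So we may assume that both states are SRE, on a system with a special factorized state.

The LGP $\gamma_x$ generated by $F_j(e_x(j))$ is controlled and covariant. By \eqref{slow}, for large $L$ it satisfies the hypothesis of Lemma \ref{straight}. That lemma and Lemma \ref{berry}(a) give $\psi\sim\psi'\otimes\chi_c$, where $c$ is an invariant Berry cocycle on all $X$-valued configurations. By Lemma \ref{berry}(c), $\chi_c=\chi_1\circ\alpha_\theta$ with $\theta$ covariant. Hence $\psi\sim\psi'$.

\emph{Surjectivity.} Let $(k_m)\in\CK(BG)$. All states in these families lie in one invertible phase. Multiplying by the image under $\Ind$ of its inverse with trivial action, we may assume this phase is trivial.

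Fix $m\ge n$ and put $N=n+m+1$, so that $E_N=E_n*E_m$. Represent $k_{N+1}$ by SRE states $\psi_e$, $e\in E_{N+1}$, with trivial on-site action and $\psi_{ge}=\psi_e$. The inclusion $E_N\subset E_{N+1}$ is null-homotopic. So Lemma \ref{lift} for the trivial group gives $\psi_e=\psi_0\circ\alpha_{F(e)}$ on $E_N$, with $F$ continuous but not necessarily equivariant.

For $z=(y,t)\in E_m\times[0,1]$ put $gz=(gy,t)$, and let $\zeta_{x,z}$ be generated by
\[
F_j\big((1-t)\,e_x(j)+t\,y\big).
\]
By \eqref{slow} and $\psi_{ge}=\psi_e$, for large $L$ the $|G|$ states $\psi_0\circ\zeta_{gx,gz}$ are as close as Proposition \ref{stab} requires. Put
\[
H(x,z)=\frac1{|G|}\sum_gP^{\zeta_{gx,gz}},\qquad\eta_{x,z}=\zeta_{x,z}\circ\alpha_{K(P^{\zeta_{x,z}},H(x,z))}.
\]
Then $\eta$ is a controlled LGP, continuous in $z$, and $\psi_0\circ\eta_{x,z}$ is the unique ground state of $H(x,z)=H(gx,gz)$.

It follows that the controlled LGP $x\mapsto\eta_{gx,gz}\circ\eta_{x,z}^{-1}$ preserves $\psi_0$. Let $c_{g,z}$ be its Berry cocycle. Let $u_z$ be the unitaries of $\eta_{\cdot,z}$, and consider the non-zero functionals
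\[
\ell_z(x,x')(A)=\psi_0\big(\eta_{x,z}(A)\,u_z(x,x')\big).
\]
By \eqref{u2}, $\ell_{gz}(gx,gx')=c_{g,z}(x,x')\,\ell_z(x,x')$. Therefore
\[
c_{gh,z}(x,x')=c_{g,hz}(hx,hx')\,c_{h,z}(x,x').
\]
By uniqueness in Lemma \ref{berry}(c), the logarithms satisfy the additive form of this identity. Averaging it over $g$, we find that $b_z=|G|^{-1}\sum_g\log c_{g,z}$ satisfies
\[
b_z(x,x')=b_{hz}(hx,hx')+\log c_{h,z}(x,x').
\]
So $e^{b_z(x,x')}\ell_z(x,x')$ is unchanged when $h$ acts on $x,x',z$ together.

By Lemma \ref{berry}(c), $b_z=\nabla\theta_z$ with $\theta_z$ continuous in $z$. Formula \eqref{u3} now shows that
\[
\Psi_z=(\psi_0\otimes\chi_1)\circ\eta_z\circ\alpha_{\theta_z}
\]
is an equivariant family over $E_m\times[0,1]$. At $t=0$ nothing depends on $y$, so it is a single $G$-invariant SRE state $\Psi$. At $t=1$ nothing depends on $x$, so $\theta_z=0$ and $\Psi_{y,1}=\psi_y\otimes\chi_1$.

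The inclusion of $E_m$ as the second factor of $E_N\subset E_{N+1}$ is equivariantly homotopic to the standard one, since $E_{N+1}$ is $N$-connected. Hence $\Psi$ has class $k_m$ in $\CK_G(E_m)$. By the injectivity already proved, its $G$-phase is the same for all $m\ge n$, and $\Ind$ maps this phase to $(k_m)$.
\end{proof}

\begin{remark}
We do not compute $\Phi^*$ for $d\ge2$, nor $\CK(BG)$ for $d\ge3$; both are questions about states without symmetry. Our on-site dimensions are bounded, unlike those of \cite{Kubota}, and we do not identify $\CK$ with the cohomology theory constructed there. Continuous groups and fermions are not treated.
\end{remark}

\appendix
\section{Proof of Proposition \ref{stab}}\label{app}

The gap estimate below follows the method of \cite{BHM}. For finite-range perturbations of on-site Hamiltonians, uniqueness of the ground state is due to Yarotsky \cite{Yar}. We give a full proof because we need a version that assumes only closeness of states and is uniform in the on-site dimensions.

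\begin{lemma}\label{gap}
Given $f$, $d$ and $0<\kappa\le1$ there is $\eps>0$ with the following property. Let $H$ be an $f$-localized Hamiltonian with $H_j\ge\kappa P_j$ and $\psi_0(H_j)\le\eps$ for all $j$. Then for every box $\Gamma$ the operator $H^\Gamma=\sum_{j\in\Gamma}\CE_{\bar\Gamma}(H_j)$ has a simple lowest eigenvalue and gap at least $\kappa/2$, and $H$ has a unique ground state.
\end{lemma}

\begin{proof}
We repeatedly use that a self-adjoint $T\in\SA_B$ with $T\Omega=0$ satisfies
\begin{equation}\label{rel}
\pm T\le\|T\|\sum_{l\in B}P_l .
\end{equation}
Also, if a self-adjoint chain $T$ has $T_j\Omega=0$, then $T_j=\sum_{r\ge0}T_{j,r}$, where
\begin{equation}\label{shell}
T_{j,r}=\big(\CE_{\overline{B_r(j)}}-\CE_{\overline{B_{r-1}(j)}}\big)(T_j)\in\SA_{B_r(j)}
\end{equation}
and $B_{-1}=\emptyset$. These terms annihilate $\Omega$, and their norms decay as $f(r)$.

\emph{Step 1: a small perturbation.} Fix a large $r_0$ and take $\eps=f(r_0)$. Put $T_j=H_j-\kappa P_j\ge0$ and $\Pi=\Pi_{B_{r_0}(j)}$. Then $\|\Pi T_j\Pi\|\le3f(r_0)$, and positivity gives $\|T_j\Pi\|\le C\sqrt{f(r_0)}$. Define
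\[
h_j=(1-\Pi)T_j(1-\Pi),\qquad V_j=T_j-h_j,\qquad H^0_j=\kappa P_j+h_j .
\]
Then $h_j\ge0$ and $h_j\Omega=0$. Moreover $\|V_j\|\le C\sqrt{f(r_0)}$, and $V_j$ is within $2f(r)$ of $\SA_{B_r(j)}$ for $r\ge r_0$. So $H=H^0+V$ with $H^0\in\fB$ and $V\in\delta\fB$, where $\delta=f(r_0)^{1/4}$ and $\fB$ does not depend on $r_0$. We may take $\delta$ as small as we wish. These properties survive the application of $\CE_{\bar\Gamma}$.

\emph{Step 2: the gap.} Work in $\Gamma$, identifying chains with their sums. The operator $H^0\ge\kappa\sum_jP_j$ has ground vector $\Omega$ and gap at least $\kappa$. Suppose the gap of $H^0+sV$ is at least $\kappa/2$ for $s\in[0,s_0]$. Let $\alpha$ be the flow of (L3) up to $s_0$, with $\Delta=\kappa/2$. By (L1) and (L3),
\[
\alpha(H^0+s_0V)=H^0+J,\qquad J\in\delta\fB'.
\]
This operator has ground vector $\Omega$, so $\Omega$ is an eigenvector of $J$.

Order the sites, and put $J'_k=\CE_{\{l<k\}}\big(J-\CE_{\{k\}}J\big)$. These terms sum to $J-\psi_0(J)$ and annihilate $\Omega$. Since $\|J_j-\CE_{\{k\}}J_j\|\le\delta f(|j-k|)$, they form a chain in $\delta\fB''$ for another fixed bounded set $\fB''$. By \eqref{shell} and \eqref{rel},
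\[
H^0+J-\psi_0(J)=H^0+\sum_{k,r}J'_{k,r}\ge(\kappa-C\delta)\sum_jP_j .
\]
For small $\delta$ the gap at $s_0$ is thus at least $3\kappa/4$. By continuity of eigenvalues we can take $s_0=1$.

\emph{Step 3: uniqueness.} Let $\Gamma$ increase to $\ZZ^d$. Limit points of the finite-volume ground states are ground states of $H$. The flows $\alpha$ converge by (L2), and each $J'_{k,r}$ converges along a common subsequence. In the limit, $\alpha(H)$ defines the same derivation as
\[
\tilde H=\kappa\sum_jP_j+\sum_{j,r}h_{j,r}+\sum_{k,r}J'_{k,r}.
\]
It suffices to show that every ground state $\rho$ of $\tilde H$ equals $\psi_0$.

Put $n_l=\rho(P_l)$ and $Z=B_R(0)$. Sum the ground state inequality over $A=|0_Z\rangle\langle i|$, where $i$ runs over a basis of $\CV_Z$. This gives
\[
\sum_T\rho\big(\CE_Z(T)-T\big)\ge0,
\]
with $T$ running over the terms of $\tilde H$. Terms whose ball lies outside $Z$ contribute zero. Terms whose ball lies inside $Z$ have $\CE_Z(T)=0$. Among these, the $P_j$ contribute $-\kappa\sum_{l\in Z}n_l$, and by \eqref{rel} the $J'_{k,r}$ contribute at most $C\delta\sum_{l\in Z}n_l$. The inside terms $h_{j,r}$ contribute $-\sum_{j\in Z}\rho(h_j)\le0$, up to terms whose balls meet both $Z$ and $\bar Z$.

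By \eqref{rel}, a term of this last kind with ball $B_r(j)$ contributes at most $Cf(r)\sum_{l\in B_r(j)}n_l$, and $2r\ge\big||l|-R\big|$ for each such $l$. For small $\delta$ we conclude that
\[
\frac\kappa2\sum_{|l|\le R}n_l\le\sum_lf\big(\big||l|-R\big|\big)\,n_l .
\]
Multiply by $(R+R_0)^{-d-2}$ and sum over $R\ge0$. Using $|l|+R_0\le(R+R_0)\big(1+\big||l|-R\big|\big)$, we get
\[
\frac{\kappa}{2(d+1)}\sum_l\frac{n_l}{(|l|+R_0)^{d+1}}\le C\sum_l\frac{n_l}{(|l|+R_0)^{d+2}},
\]
with $C$ independent of $R_0\ge1$. Both sums converge. For large $R_0$ this forces all $n_l$ to vanish, so $\rho=\psi_0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{stab}]
Let $H=\sum_kt_kP^{\zeta_k}$, and choose $i$ with $t_i\ge1/n$. The Hamiltonian $\zeta_i(H)$ lies in a bounded set depending only on $f$ and $d$, and $\zeta_i(H_j)\ge P_j/n$. Since $\psi_0\circ\zeta_k$ vanishes on $P_j^{\zeta_k}$, closeness gives $\psi_0(\zeta_i(H_j))\le2\eps+2f(1/\eps)$ for small $\eps$. So Lemma \ref{gap} applies with $\kappa=1/n$, and $H$ has a unique ground state.

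The segment from $H$ to $H'$ is a finite union of closed intervals, on each of which one index $i$ works. On such an interval the operators $\zeta_i(H(s))^\Gamma$ are affine in $s$ and have gap at least $1/(2n)$, so their ground states are transported as in (L3). As $\Gamma$ increases, these states converge to the unique infinite-volume ground states. By (L2) the flows converge to the flow of $K(\zeta_i(H),\zeta_i(H'))=\zeta_i(K(H,H'))$. Conjugating back by $\zeta_i$ and composing over the intervals completes the proof.
\end{proof}

\end{document}
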